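\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\gr}{{\mathbb G}}
\newcommand{\cals}{{\mathcal S}}
\newcommand{\calk}{{\mathcal K}}
\newcommand{\calc}{{\mathcal C}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ind}[1]{{\bf 1}_{\{#1\}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Random walks through sparse random interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a multidimensional version of the random walk in a sparse random environment of Matzavinos, Roitershtein and Seol. The simple random walk on $\zz^d$, $d\geq 2$, is perturbed on widely spaced slabs, each carrying a stationary and ergodic environment that is elliptic in the normal direction. The disorder need not be weak, mixing, reversible or balanced. We show that the environment seen from the particle on a slab has an invariant density, and we prove a quenched invariance principle. The limit is a multi-skewed Brownian motion that slides along the interfaces, with deterministic coefficients. The main step is an $L^p$ bound for occupation measures that holds in every environment. The same argument gives Krylov's estimate for a Cauchy process with an arbitrary bounded drift, in every dimension. It also gives an Aleksandrov--Bakelman--Pucci estimate for non-divergence form operators with measurable coefficients on every Carnot group.
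\end{abstract}

\section{Introduction: The model}\label{intro}

Let $d=k+1\geq 2$. We write points of $\zz^d$ as $z=(y,x)$, with a \emph{normal} coordinate $y\in\zz$ and a \emph{tangential} coordinate $x\in\zz^k$. The normal unit vector is $e_0$, and $z^0=z\cdot e_0$. An \emph{environment} $\omega$ assigns to each site $z$ a probability vector $\omega_z$ on the $2d$ unit vectors. The random walk in this environment is the Markov chain $(X_n)_{n\geq0}$ that jumps from $z$ to $z+e$ with probability $\omega_z(e)$. Its \emph{quenched} law, when $X_0=z$, is denoted by $P_{z,\omega}$, and the corresponding expectation by $E_{z,\omega}$.

Matzavinos, Roitershtein and Seol \cite{mrs} introduced a walk on $\zz$ that is symmetric except at sparse marked sites $a_i$, where it steps to the right with probability $\lambda_i$. Their model is a discrete counterpart of the multi-skewed Brownian motion of Ramirez \cite{ramirez}, which describes diffusion across the interfaces of a layered medium. Its limit laws were developed further in \cite{bdimr,bdim,bdk}. In a layered medium of higher dimension, however, an interface is not described by one number. It is itself disordered, and it may push the particle sideways as well as across. We show that such an interface nevertheless acts, on large scales, as a single mark $\lambda_i$ together with a constant tangential slide.

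We now describe the model. Fix an integer $m\geq1$ and $\kappa\in(0,1/2]$, and let $\Sigma=\{1,\ldots,m\}\times\zz^k$. An \emph{interface} is a family $\omega=(\omega_z)_{z\in\Sigma}$ of probability vectors such that
\begin{equation}\label{ell}
\omega_z(e_0)\geq\kappa\quad\mbox{and}\quad\omega_z(-e_0)\geq\kappa,\qquad z\in\Sigma.
\end{equation}
The tangential probabilities are unrestricted. Let $\Omega$ be the space of interfaces, with shifts $(\theta^x\omega)_{(y,x')}=\omega_{(y,x+x')}$, $x\in\zz^k$. A law on $\Omega$ is called \emph{ergodic} if it is invariant and ergodic under this group.

Given increasing integers $(a_i)_{i\in\zz}$, interfaces $(\omega^i)_{i\in\zz}$ and an integer $N>m$, the \emph{sparse environment with spacing} $N$ is
\begin{equation}\label{senv}
\omega_{(y,x)}=
\begin{cases}
\omega^i_{(y-Na_i,\,x)}&\mbox{if } 1\leq y-Na_i\leq m\mbox{ for some } i,\\
(\frac1{2d},\ldots,\frac1{2d})&\mbox{otherwise.}
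\end{cases}
\end{equation}
We also consider a \emph{single interface} $\omega$, placed on $\Sigma$, with the simple random walk elsewhere.

Impurities confined to a bounded set do not affect the diffusive limit when $d\geq2$ \cite{szasz}, but an interface does. For $d=1$ the limit is the skew Brownian motion \cite{hs}. For $d\geq 2$, the closest earlier work is by Bogdanskii, Pavlyukevich and Pilipenko \cite{bpp}. They obtained a skew Brownian motion with a slide for \emph{periodic} membranes, and treated i.i.d.\ membranes \emph{without} sliding. The periodic oblique derivative problem is studied in \cite{bdls}.

A random slide creates the basic difficulty of the multidimensional theory: the walk selects the places it visits, and its invariant measure is unknown. For general ergodic environments this difficulty has been overcome when the invariant measure is explicit, as for reversible and doubly stochastic walks \cite{kozlov,kt}, and when the local drift vanishes \cite{lawler}. Beyond these classes, diffusive limits are usually proved under both independence and a further condition, such as weak disorder \cite{bk}. For i.i.d.\ environments, the directional zero--one law and the ballisticity conjecture were settled only recently \cite{oa1,oa2}. For ergodic environments filling $\zz^d$, even the zero--one law can fail \cite{zm,bzz}.

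We follow the plan of Lawler \cite{lawler}, which derives an invariant density from an $L^p$ bound valid in every environment. His bound comes from the convexity argument of Aleksandrov, Bakelman and Pucci (ABP), which does not apply here. Seen on an interface, the walk is a Cauchy-type process with a bounded drift. The drift and the noise have the same scaling, and neither is small. Our replacement rests on the following observation. The drift, averaged at scale $t$ against the occupation measure, is a bounded martingale as $t$ varies. Its increments control the oscillation of the occupation measure at the same scale.

The passage from a square function bound to higher integrability is familiar from the theory of weights \cite{fkp}, and we use a Littlewood--Paley identity from \cite{stein}. Freezing the direction of a vector measure that satisfies a linear equation is an idea of De Philippis and Rindler \cite{dr}. Higher integrability under cone constraints is studied in \cite{dpr,grs}, for narrow cones or for cones with special structure.

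Section~\ref{dual} introduces the walk observed on an interface and its stationary environment. The limit theorems and the estimates are stated in Section~\ref{main} and proved in Section~\ref{proofs}. The Appendix contains a kernel bound and the proof for Carnot groups.

\section{Stationary environment on an interface}\label{dual}

Consider a single interface $\omega$. The walk visits $\Sigma$ infinitely often. Let $Y_n=(y_n,x_n)$, $n\geq0$, be its successive positions in $\Sigma$. From $z=(y,x)$, the chain $Y$ picks $e$ with probability $\omega_z(e)$ and moves to $z+e$ if this site is in $\Sigma$. Otherwise the walk makes an excursion into a half-space, and $Y$ moves to $(y,x+\zeta)$.

The law $\nu$ of $\zeta$ is symmetric, charges every point of $\zz^k$, and does not depend on $\omega$. In particular $Y$ is irreducible. Write $\hat f(\xi)=\int e^{-i\xi\cdot x}f(dx)$. Conditioning on the first step in the half-space gives $2d\,\hat\nu=1+\hat\nu^2+2\hat\nu\sum_{j=1}^k\cos\xi_j$. Hence
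\begin{equation}\label{nu}
1-\hat\nu(\xi)=\sqrt{\sigma^2+2\sigma}-\sigma\leq|\xi|,\qquad \mbox{where } \sigma=\sum_{j=1}^k(1-\cos\xi_j).
\end{equation}
Thus $1-\hat\nu^n\leq n|\xi|$. By the truncation inequality and L\'evy's maximal inequality, the first $n$ partial sums of independent copies of $\zeta$ exceed $r$ in norm with probability at most $Cn/r$. The other moves of $Y$ have length one, so
\begin{equation}\label{disp}
P_{z,\omega}\Bigl(\max_{i\leq n}|x_i-x_0|>r\Bigr)\leq \frac{Cn}{r},\qquad \omega\in\Omega,\ z\in\Sigma,\ r>0.
\end{equation}

The \emph{environment seen from the particle} is the Markov chain $(y_n,\theta^{x_n}\omega)$ on $\ol\Omega=\{1,\ldots,m\}\times\Omega$. We denote its transition operator by $\Pi$. For a law $P$ on $\Omega$, let $\ol P$ be the product of the uniform law on $\{1,\ldots,m\}$ with $P$. A function $f$ on $\ol\Omega$ defines the function $f_\omega(y,x)=f(y,\theta^x\omega)$ on $\Sigma$.

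\begin{theorem}\label{inv-thm}
There are $p>1$ and $C<\infty$, depending only on $d,m,\kappa$, with the following property. For every ergodic law $P$, there is exactly one $\Pi$-invariant probability measure $Q\ll\ol P$. It is equivalent to $\ol P$, the chain is ergodic under $Q$, and $\|dQ/d\ol P\|_{L^p(\ol P)}\leq C$.
\end{theorem}

Define the local drift and the exit probabilities by
\begin{gather*}
D(y,\omega)=\sum_e\omega_{(y,0)}(e)\,e,\\
A^+(y,\omega)=\ind{y=m}\omega_{(y,0)}(e_0),\qquad A^-(y,\omega)=\ind{y=1}\omega_{(y,0)}(-e_0),
\end{gather*}
and let $A=A^++A^-$. The \emph{effective drift} and the \emph{permeability} of $P$ are
\begin{equation}\label{gamma}
\gamma(P)=\frac{E_Q(D)}{E_Q(A)}\in\rr^d\qquad\mbox{and}\qquad\lambda(P)=\frac{E_Q(A^+)}{E_Q(A)}\in(0,1).
\end{equation}
The conditional mean of $y_1-y_0$ is $D^0-A^++A^-$, and its $Q$-average vanishes by stationarity. Therefore $\gamma^0=2\lambda-1\in(-1,1)$.

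\section{Asymptotic behavior and occupation estimates}\label{main}

\subsection{A single interface}

Let $B$ be a Brownian motion in $\rr^d$ with covariance matrix $I/d$. For a process $Z$, let $L^a$ be the symmetric local time of $Z^0$ at $a$. It is defined by Tanaka's formula with the convention $\mbox{sign}(0)=0$. Consider the equation
\begin{equation}\label{sde}
Z_t=z+B_t+\gamma L^0_t.
\end{equation}
By \cite{hs}, when $|\gamma^0|<1$ the normal component of \eqref{sde} has a pathwise unique strong solution. This solution is the skew Brownian motion, whose excursions are positive with probability $(1+\gamma^0)/2$. The tangential components are then explicit.

\begin{theorem}\label{one-thm}
Consider a single interface with an ergodic law $P$. For $P$-almost every $\omega$, the following holds. Whenever $z_N\in\zz^d$ and $z_N/N\to z$, the law of $(N^{-1}X_{\lfloor N^2t\rfloor})_{t\geq0}$ under $P_{z_N,\omega}$ converges weakly to the law of the solution of \eqref{sde} with $\gamma=\gamma(P)$.
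\end{theorem}

Weak convergence of processes always refers to the Skorokhod topology. The exceptional set of environments does not depend on the starting points, and this allows us to pass to many interfaces.

\subsection{Sparse interfaces}

\begin{theorem}\label{many-thm}
Suppose that each $\omega^i$ has an ergodic law $P_i$, the joint law being arbitrary. Let $X^N$ be the walk in the environment \eqref{senv}, started at $z_N$. For almost every $(\omega^i)_{i\in\zz}$, and whenever $z_N/N\to z$, the quenched law of $(N^{-1}X^N_{\lfloor N^2t\rfloor})_{t\geq0}$ converges weakly to the law of the unique solution of
\begin{equation}\label{msde}
Z_t=z+B_t+\sum_{i\in\zz}\gamma(P_i)\,L^{a_i}_t.
\end{equation}
\end{theorem}

Put $d_i=a_i-a_{i-1}$ and $\lambda_i=\lambda(P_i)$. Started at $a_i$, the process $Z^0$ hits $a_{i+1}$ before $a_{i-1}$ with odds $\lambda_i/d_{i+1}$ to $(1-\lambda_i)/d_i$. These are the odds for the walk of \cite{mrs} with marks $\lambda_i$ at the sites $a_i$. Thus the one-dimensional model governs the normal motion of the limit in every dimension, and the recurrence criteria of \cite{mrs} apply to $Z^0$.

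In Theorem~\ref{many-thm} the spacing grows with the diffusive scale. We make no claim about the long-time behavior at a fixed $N$.

\subsection{Occupation estimates}

The results above rest on the following inequality. We write $\|\cdot\|_1$ also for the total variation of a measure, and $q=p/(p-1)$ throughout.

\begin{theorem}\label{est-thm}
For every $k\geq1$ and $M<\infty$ there are $p>1$, with $q>k$, and $C<\infty$ such that the following holds. Let $U$ be a finite positive measure on $\rr^k$, let $V$ be an $\rr^k$-valued measure with $|V|\leq MU$, and let $S$ be a finite signed measure. If
\begin{equation}\label{pde}
(-\Delta)^{1/2}U+\mbox{\rm div}\,V=S,
\end{equation}
then $U$ has a density, and
\begin{equation}\label{est}
\|U\|_p\leq CR^{-k/q}\bigl(\|U\|_1+R\|S\|_1\bigr)\qquad\mbox{for all } R>0.
\end{equation}
\end{theorem}

The point is that $M$ is arbitrary. For $k=1$, the inequality is close to Zygmund's theorem on analytic functions with bounded argument. For $k\geq2$ and large $M$, H\"older estimates for the dual equation are known \cite{silvestre}, but we know of no earlier $L^p$ bound of this kind. See \cite{gs} for the difficulties with nonlocal ABP estimates.

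Let $\calc$ be the Cauchy process in $\rr^k$, with $E(e^{i\xi\cdot\calc_t})=e^{-t|\xi|}$.

\begin{corollary}\label{kry}
{\rm (a)} There are $q>k$ and $C$, depending only on $d,m,\kappa$, such that for every interface $\omega$, every $z\in\Sigma$, $R\geq2$ and $f:\Sigma\to[0,\infty)$,
\begin{equation}\label{dkry}
\frac1R\,E_{z,\omega}\sum_{n\leq R}f(Y_n)\leq C\Bigl(R^{-k}\sum_{z'\in\Sigma}f(z')^q\Bigr)^{1/q}.
\end{equation}
{\rm (b)} Let $Z_t=x+\calc_t+\int_0^tb_s\,ds$, where $b$ is progressively measurable for a filtration in which $\calc$ is a L\'evy process, and $|b|\leq M$. There are $q$ and $C$, depending only on $k$ and $M$, such that for all measurable $f\geq 0$,
\[
E\int_0^\infty e^{-t}f(Z_t)\,dt\leq C\|f\|_q.
\]
\end{corollary}

\subsection{Ergodic environments with rare long jumps}

The case $m=1$ can be read as a statement about an environment that fills the whole lattice. In contrast with the examples in \cite{zm,bzz}, an arbitrarily small rate of Cauchy-type jumps forces a deterministic velocity.

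\begin{corollary}\label{long}
Take any stationary and ergodic nearest-neighbor environment on $\zz^k$, and $\veps\in(0,1]$. Let $(x_n)$ start at $0$. At each step, let it jump according to $\nu$ with probability $\veps$, and according to the environment otherwise. There is a deterministic $v\in\rr^k$ such that, in almost every environment, $(N^{-1}x_{\lfloor Nt\rfloor})_{t\geq0}$ converges weakly to $(vt+\calc_{\veps t})_{t\geq0}$.
\end{corollary}

\subsection{Balanced diffusions on Carnot groups}

The proof of Theorem~\ref{est-thm} uses scaling and translation invariance, but commutativity is not essential. It therefore applies to another class of balanced motions for which the convexity argument is unavailable.

Let $\gr$ be a Carnot group of homogeneous dimension $n\geq3$, for instance the Heisenberg group. Let $X_1,\ldots,X_r$ be left-invariant vector fields forming a basis of its first layer. Let $\calk$ be the convex set of symmetric $r\times r$ matrices with eigenvalues in $[\kappa,\kappa^{-1}]$. For $a:\gr\to\calk$, put $L_a=\sum_{i,j}a_{ij}X_iX_j$.

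\begin{theorem}\label{carnot-thm}
There are $q<\infty$ and $C<\infty$, depending only on $\gr$, the basis and $\kappa$, such that the following holds. If $O$ is an open subset of the unit ball, $a:\gr\to\calk$ is measurable and $h\in C^2(O)\cap C(\ol O)$, then
\[
\sup_Oh\leq\sup_{\partial O}h+C\,\|(L_ah)^-\|_{L^q(O)}.
\]
\end{theorem}

The problem of finding such an estimate is discussed in \cite{dgn}, where it is shown that $q<n$ is impossible in general. Its absence is the reason why Harnack's inequality on the Heisenberg group is proved in \cite{gt} only for small ellipticity ratio. To our knowledge, no finite $q$ was previously known for general $\kappa$. We do not determine the best exponent, here or in Theorem~\ref{est-thm}.

\section{Proofs}\label{proofs}

\subsection{Proof of Theorem~\ref{est-thm}}\label{est-proof}

Convolution with a smooth probability density preserves the hypotheses and does not increase $\|U\|_1$ or $\|S\|_1$. By weak compactness in $L^p$, we may therefore assume that $U$ is a nonzero function in $L^1\cap L^\infty$.

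Let $H_t=e^{-t(-\Delta)^{1/2}}$ denote both the Poisson semigroup and its kernel. The kernel is comparable to $t(t+|x|)^{-k-1}$. Put
\[
u_t=H_tU>0,\qquad v_t=H_tV,\qquad b_t=\frac{v_t}{u_t},\qquad w_t=\frac{|v_t|^2}{u_t}.
\]
Then $|b_t|\leq M$. We write $\nabla$ for the gradient in $(t,x)$. Since $t|\nabla H_t|\leq CH_t$,
\begin{equation}\label{triv}
t|\nabla u_t|\leq Cu_t.
\end{equation}

Let $p=1+\veps$, where $\veps\in(0,1)$ will be chosen later, and let $F(t)=\int u_t^p$. Harmonicity of $u$ gives $F''=p\veps\int u_t^{\veps-1}|\nabla u_t|^2$. Moreover,
\begin{equation}\label{tail}
F(t)\leq C\|U\|_1^p\,t^{-kp/q},\qquad t|F'(t)|\leq CF(t),
\end{equation}
and $F(0+)=\|U\|_p^p$. Integrating twice from infinity, we get the identity \cite[Chapter~IV]{stein}
\begin{equation}\label{lp}
\|U\|_p^p=p\veps\int_0^\infty\!\!\int u_t^{\veps-1}\,t^2|\nabla u_t|^2\,dx\,\frac{dt}t.
\end{equation}
We will bound the double integral by $C\|U\|_p^p$ plus lower order terms, with $C$ independent of $\veps$.

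For $\vartheta\in(0,1)$ define $\Theta_t^\vartheta=H_{t-\vartheta t}\,w_{\vartheta t}-w_t$. Expanding the square and using the semigroup property, we find
\[
\Theta_t^\vartheta(x)=H_{t-\vartheta t}\bigl[u_{\vartheta t}\,|b_{\vartheta t}-b_t(x)|^2\bigr](x)\geq0.
\]
Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
H_{t-\vartheta t}\bigl|H_{\vartheta t}(V-\beta U)\bigr|(x)\leq\bigl(u_t(x)\Theta_t^\vartheta(x)\bigr)^{1/2}\qquad\mbox{for }\beta=b_t(x).
\end{equation}

\begin{lemma}\label{mart}
For all $\veps,\vartheta\in(0,1)$,
\[
\int_0^\infty\!\!\int u_t^\veps\,\Theta_t^\vartheta\,dx\,\frac{dt}t\leq e\,M^2\log(1/\vartheta)\,\|U\|_p^p.
\]
\end{lemma}

\begin{proof}
Fix $t_0>0$ and put $t_i=\vartheta^it_0$. Let $(\eta_i)$ be the Markov chain whose step from $\eta_i$ to $\eta_{i+1}$ has kernel $H_{t_i-t_{i+1}}$. Start it from Lebesgue measure, and let $E$ denote integration against the resulting $\sigma$-finite law. Each $\eta_i$ is distributed according to Lebesgue measure.

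The process ${\sf u}_i=u_{t_i}(\eta_i)$ is a martingale. The process ${\sf w}_i=w_{t_i}(\eta_i)$ satisfies $0\leq{\sf w}_i\leq M^2{\sf u}_i$, and its conditional increment at step $i$ is $\Theta_{t_i}^\vartheta(\eta_i)\geq0$. Let ${\sf m}_i=\max_{l\leq i}{\sf u}_l^\veps$, which is adapted and nondecreasing. For every $J\geq1$,
\begin{align*}
\sum_{i<J}\int u_{t_i}^\veps\Theta_{t_i}^\vartheta\,dx
&\leq\sum_{i<J}E\bigl[{\sf m}_i({\sf w}_{i+1}-{\sf w}_i)\bigr]
\leq\sum_{i<J}E\bigl[{\sf m}_{i+1}{\sf w}_{i+1}-{\sf m}_i{\sf w}_i\bigr]\\
&\leq M^2E[{\sf m}_J{\sf u}_J]
\leq M^2\bigl\|\max_{l\leq J}{\sf u}_l\bigr\|_p^\veps\,\|{\sf u}_J\|_p
\leq M^2q^\veps\|U\|_p^p.
\end{align*}
All the terms are finite because $U\in L^1\cap L^\infty$. The last step is Doob's inequality, applied conditionally on $\eta_0$. Note that $q^\veps=(1+1/\veps)^\veps\leq e$.

Let $J\to\infty$ and integrate over $t_0\in[\vartheta T,T]$ against $dt_0/t_0$. This gives the asserted bound for the integral over $t\leq T$. Finally, let $T\to\infty$.
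\end{proof}

The next lemma is standard, and we prove it in the Appendix.

\begin{lemma}\label{symbol}
Let $\ell\in\{0,1\}$. Suppose that $\mu$ is smooth on $\rr^k\setminus\{0\}$ and $|\partial^\alpha\mu(\xi)|\leq C_0|\xi|^{\ell-|\alpha|}$ for $|\alpha|\leq k+2$. Then the function with Fourier transform $\mu(\xi)e^{-t|\xi|}$ is bounded in absolute value by $C(k)\,C_0\,(t+|x|)^{-k-\ell}$.
\end{lemma}

We now use the equation. For a constant vector $\beta$ with $|\beta|\leq M$, put $W=V-\beta U$. Then \eqref{pde} becomes
\[
(|\xi|+i\beta\cdot\xi)\,\hat U=\hat S-i\xi\cdot\hat W.
\]
Each component of $\nabla u_t$ has Fourier transform $\varsigma(\xi)e^{-t|\xi|}\hat U$, where $\varsigma$ is $-|\xi|$ or some $i\xi_j$. Put $\mu=\varsigma/(|\xi|+i\beta\cdot\xi)$. This transform then equals
\[
\mu\,e^{-t|\xi|}\,\hat S-i\mu\,\xi\,e^{-t|\xi|/2}\cdot\widehat{H_{t/2}W}.
\]
The multipliers $\mu$ and $\mu\xi$ satisfy the hypothesis of Lemma~\ref{symbol} with $\ell=0$ and $\ell=1$ respectively, uniformly in $|\beta|\leq M$. Therefore, for all $t$, $x$ and $\beta$,
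\[
t|\nabla u_t(x)|\leq C\,H_{t/2}|H_{t/2}W|(x)+CJ_t(x),\qquad J_t=t\,(t+|\cdot|)^{-k}*|S|.
\]
Choose $\beta=b_t(x)$ and apply \eqref{cs}. If the first term on the right is the larger one, square the inequality. Otherwise multiply it by \eqref{triv}. In both cases,
\begin{equation}\label{key}
t^2|\nabla u_t|^2\leq C\,u_t\,\bigl(\Theta_t^{1/2}+J_t\bigr),
\end{equation}
where $\Theta_t^{1/2}$ stands for $\Theta_t^\vartheta$ with $\vartheta=1/2$, and $C=C(k,M)$.

In \eqref{lp}, use \eqref{key} for $t\leq R$ and \eqref{triv} for $t>R$. By Lemma~\ref{mart} and H\"older's inequality,
\[
\|U\|_p^p\leq C_1\veps\|U\|_p^p+C\|U\|_p^\veps\int_0^R\|J_t\|_p\frac{dt}t+C\int_R^\infty F(t)\frac{dt}t,
\]
where $C_1$ depends only on $k$ and $M$. Fix $\veps$ so small that $C_1\veps\leq1/2$ and $q>k$. From now on constants may depend on $\veps$. Young's inequality gives $\|J_t\|_p\leq Ct^{1-k/q}\|S\|_1$. Together with \eqref{tail}, this yields
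\[
\|U\|_p^p\leq C\|U\|_p^\veps\,R^{1-k/q}\|S\|_1+C\bigl(R^{-k/q}\|U\|_1\bigr)^p.
\]
Since $\|U\|_p<\infty$, we obtain \eqref{est}. \qed

\subsection{Proof of Corollary~\ref{kry}}

{\bf (a)} Let $\Pi_\omega$ be the transition matrix of $Y$, let $\rho=1-1/R$, and put $G=\sum_{n\geq0}\rho^n\Pi_\omega^n(z,\cdot)$. Then $G=\delta_z+\rho\,G\Pi_\omega$ and $\|G\|_1=R$. Hence $\|G-G\Pi_\omega\|_1\leq2$. For $x\in\zz^k$ and a tangential unit vector $e$, let
\[
g(x)=\sum_yG(y,x)A_\omega(y,x),\qquad j_e(x)=\sum_yG(y,x)\,\omega_{(y,x)}(e).
\]
Summing $G-G\Pi_\omega$ over the normal coordinate gives
\begin{equation}\label{flux}
g-\nu*g+\sum_e\bigl(j_e-j_e(\cdot-e)\bigr)=s,\qquad \mbox{with } \|s\|_1\leq2.
\end{equation}
By \eqref{ell}, $G(y+1,x)\geq\rho\kappa\,G(y,x)$ for $y<m$, and $g(x)\geq\kappa\,G(m,x)$. Thus
\begin{equation}\label{comp}
G(y,x)\leq(2/\kappa)^mg(x),\qquad 0\leq j_e\leq M_0\,g,\qquad M_0=m(2/\kappa)^m.
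\end{equation}

We convert \eqref{flux} into \eqref{pde}. Let $\chi$ be a smooth even real function, supported in $\{|\xi|\leq1\}$ and equal to $1$ near $0$. Consider the multipliers
\[
\mu_1=\chi\,\frac{1-\hat\nu}{|\xi|},\qquad\mu_2=\chi,\qquad\mu_e=\chi\int_0^1e^{-i\tau\xi\cdot e}\,d\tau.
\]
For each of them, $\mu-1$ satisfies the hypothesis of Lemma~\ref{symbol} with $\ell=1$. For $\mu_1$ this follows from \eqref{nu}, because $2\sigma$ is smooth and equals $|\xi|^2+O(|\xi|^4)$.

Let $K_1,K_2,K_e$ be the real functions whose Fourier transforms are these multipliers times $e^{-T|\xi|}$. By Lemma~\ref{symbol}, each differs from $H_T$ by at most $C(T+|x|)^{-k-1}\leq C'H_T(x)/T$. Fix $T=T(k)$ so large that all of them lie between $\frac12H_T$ and $\frac32H_T$. Regard $g$, $j_e$ and $s$ as atomic measures on $\rr^k$, and put
\[
U=g*K_1,\qquad V=\sum_ee\,(j_e*K_e),\qquad S=s*K_2.
\]
Since $i(\xi\cdot e)\mu_e=\chi\,(1-e^{-i\xi\cdot e})$, equation \eqref{flux} implies \eqref{pde}. Moreover $U\geq0$, $|V|\leq6kM_0U$, $\|U\|_1\leq 2R$ and $\|S\|_1\leq3$. Theorem~\ref{est-thm} gives $\|U\|_p\leq CR^{1-k/q}$.

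On the unit cube centered at $x\in\zz^k$ we have $U\geq c\,g(x)$. By \eqref{comp}, it follows that $\|G\|_{\ell^p(\Sigma)}\leq CR^{1-k/q}$. As $\rho^n\geq1/4$ for $n\leq R$, H\"older's inequality proves \eqref{dkry}.

\medskip\noindent
{\bf (b)} Define $U(f)=E\int_0^\infty e^{-t}f(Z_t)\,dt$ and $V(f)=E\int_0^\infty e^{-t}f(Z_t)b_t\,dt$. Then $|V|\leq MU$, and It\^o's formula gives \eqref{pde} with $S=\delta_x-U$. Apply \eqref{est} with $R=1$. \qed

\subsection{Proof of Theorem~\ref{inv-thm}}

For an integer $R\geq2$, let $Q_R=R^{-1}\sum_{n<R}\ol P\,\Pi^n$. Let $f\geq0$ be bounded and measurable, and start $Y$ with $x_0=0$. Split $\Sigma$ into the region $|x|\leq R$ and the shells $2^{j-1}R<|x|\leq2^jR$, $j\geq1$.

By \eqref{disp}, the $j$-th shell is visited within $R$ steps with probability at most $C2^{-j}$. Apply \eqref{dkry} from the first such visit, with $f_\omega$ restricted to the shell. Averaging over $\omega$ and using Jensen's inequality, we obtain
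\begin{align*}
Q_R(f)&\leq C\sum_{j\geq0}2^{-j}\,E_P\Bigl[\Bigl(R^{-k}\sum_{y}\sum_{|x|\leq2^jR}f_\omega(y,x)^q\Bigr)^{1/q}\Bigr]\\
&\leq C\sum_{j\geq0}2^{-j(1-k/q)}\,\|f\|_{L^q(\ol P)}.
\end{align*}
The series converges because $q>k$. Hence the measures $Q_R$ have densities that are bounded in $L^p(\ol P)$. Let $Q$ be a weak limit point in this space. It is invariant, since $|Q_R(\Pi f-f)|\leq2\|f\|_\infty/R$.

The remaining assertions follow from Kozlov's argument \cite{kozlov}. Suppose that $F\subset\ol\Omega$ is measurable and that, on a set of positive $\ol P$-measure, $\Pi^n{\bf 1}_F=0$ for all $n\geq0$. By irreducibility of $Y$, the shift-invariant event
\[
\{\omega:\ (y,\theta^x\omega)\notin F\mbox{ for all } (y,x)\in\Sigma\}
\]
has positive probability. It then has probability one, so $\ol P(F)=0$.

Apply this to $F=\{dQ/d\ol P=0\}$, for which $Q(\Pi^n{\bf 1}_F)=Q(F)=0$. We conclude that $Q$ is equivalent to $\ol P$. Applying it to the complement of an invariant set of positive measure shows that the chain is ergodic under $Q$. The same reasoning covers any invariant probability measure that is absolutely continuous with respect to $\ol P$. Equivalent ergodic measures coincide, so $Q$ is unique. \qed

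\subsection{Proof of Theorem~\ref{one-thm}}

We first use \eqref{dkry} to make the ergodic theorem uniform in the starting point.

\begin{lemma}\label{ulln}
Let $f$ be bounded and measurable on $\ol\Omega$. For $P$-almost every $\omega$ and every integer $K\geq2$,
\[
\lim_{N\to\infty}\ \sup_{z\in\Sigma,\,|z|\leq KN}\ \frac1N\,E_{z,\omega}\max_{n\leq KN}\Bigl|\sum_{i<n}\bigl(f_\omega(Y_i)-E_Q(f)\bigr)\Bigr|=0.
\]
\end{lemma}

\begin{proof}
We may assume that $E_Q(f)=0$. For an integer $T\geq1$, write
\[
f=r_T+h_T-\Pi h_T,\qquad r_T=\frac1T\sum_{n<T}\Pi^nf,\qquad h_T=\frac1T\sum_{n<T}\sum_{i<n}\Pi^if.
\]
By the mean ergodic theorem, $r_T\to0$ in $Q$-probability. Since $\ol P\ll Q$ and $|r_T|\leq\|f\|_\infty$, the convergence also holds in $L^q(\ol P)$.

The partial sums of $(h_T-\Pi h_T)_\omega(Y_i)$ form a martingale with bounded increments, up to a bounded term. By Doob's inequality, they contribute $O(N^{-1/2})$ to the expression in the lemma.

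For $r_T$, fix $K'>2K$. By \eqref{disp}, the chain leaves $\{|x|\leq K'N\}$ within $KN$ steps with probability at most $CK/K'$. This event contributes at most $CK^2\|f\|_\infty/K'$. By \eqref{dkry}, the remaining contribution is at most
\[
C(K)\Bigl(N^{-k}\sum_y\sum_{|x|\leq K'N}|r_T(y,\theta^x\omega)|^q\Bigr)^{1/q}.
\]
By the ergodic theorem for the shifts, the upper limit of this quantity as $N\to\infty$ is almost surely at most $C(K,K')\|r_T\|_{L^q(\ol P)}$. Let $T\to\infty$, and then $K'\to\infty$.
\end{proof}

Fix $\omega$ for which the lemma holds for $A$ and for the coordinates of $D$. Extend $A_\omega$ and $D_\omega$ by zero outside $\Sigma$, and let $\varphi(y,x)=\mbox{dist}(y,[1,m])$. We have the Doob decompositions
\begin{equation}\label{doob}
X_n=z_N+M_n+\sum_{i<n}D_\omega(X_i),\qquad\varphi(X_n)=\varphi(z_N)+M_n'+\Lambda_n,
\end{equation}
where $\Lambda_n=\sum_{i<n}A_\omega(X_i)$, and $M$ and $M'$ are martingales with bounded increments. The conditional increments of $\varphi(X_n)^2$ are at most $1$. Hence, for a fixed integer $T$, the expectation of $\Lambda_{N^2T}$ is $O(N)$.

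Let $\ell_N$ be the number of visits to $\Sigma$ before time $N^2T$. Until its first visit the walk is simple. So the probability that this visit happens before time $N^2T$, at a point with $|z|>KN$, is small for large $K$, uniformly in $N$. Otherwise we can apply Lemma~\ref{ulln} at the first visit.

Taking $f=A$, we see that $\ell_N\geq KN$ implies $\Lambda_{N^2T}\geq KN\,E_Q(A)/2$, outside an event whose probability tends to zero. By Markov's inequality, $\ell_N/N$ is therefore tight. Next take the coordinates of $f=D-\gamma A$, which has $Q$-mean zero. We obtain
\begin{equation}\label{avg}
\frac1N\max_{n\leq N^2T}\Bigl|\sum_{i<n}D_\omega(X_i)-\gamma\Lambda_n\Bigr|\to0\qquad\mbox{in probability.}
\end{equation}

Outside $\Sigma$, the increments of $M$ have conditional covariance $I/d$, and $\ell_N=o(N^2)$ in probability. By the martingale invariance principle, $N^{-1}M_{\lfloor N^2t\rfloor}$ converges weakly to $B$. The rescaled martingales $M'$ are tight, with continuous limit points. The same holds for $\Lambda$, because
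\[
\Lambda_b-\Lambda_a\leq1+\max_{a\leq i\leq j\leq b}|M'_j-M'_i|,\qquad a\leq b.
\]
To see this, apply \eqref{doob} at the first and last visits to $\Sigma$ in $[a,b)$, where $\varphi=0$.

By \eqref{doob} and \eqref{avg}, the diffusively rescaled processes $(X,M,M',\Lambda)$ are jointly tight. Every limit point $(Z,B,B',L)$ is continuous and satisfies
\[
Z=z+B+\gamma L,\qquad|Z^0|=|z^0|+B'+L.
\]
The second moments of the rescaled martingales are bounded, so $B$ and $B'$ are martingales in the joint filtration. The process $L$ is nondecreasing and starts at $0$. It increases only when $Z^0=0$, since $\varphi A_\omega=0$ everywhere. Tanaka's formula now gives
\[
|Z^0_t|=|z^0|+\int_0^t\mbox{sign}(Z^0_s)\,dB^0_s+L^0_t.
\]
By uniqueness of the semimartingale decomposition, $L=L^0$. Thus $Z$ solves \eqref{sde}, and uniqueness for that equation completes the proof. \qed

\subsection{Proof of Theorem~\ref{many-thm}}

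Almost surely, the conclusion of Theorem~\ref{one-thm} holds for every $\omega^i$. Fix such a family.

Let $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which $Z^0$ has moved by $1/4$. The $a_i$ are distinct integers, so between two such times the process meets at most one interface. Hence \eqref{msde} is solved, uniquely, by concatenating solutions of translates of \eqref{sde}. During each period $Z^0$ crosses an interval of length $1/8$ on which it moves as $B^0$. By continuity of $B^0$, it follows that $\tau_j\to\infty$.

Define $\tau_j^N$ in the same way for the rescaled walk. Suppose that $z_N/N\to z$, and let $a_i$ be a point nearest to $z^0$. For large $N$, the walk meets no interface other than the $i$-th before $\tau_1^N$. Since $|\gamma^0(P_i)|<1$, the skew Brownian motion crosses each level immediately after hitting it. So the exit time is almost surely a continuous functional of the limiting path. By Theorem~\ref{one-thm}, the rescaled walk stopped at $\tau_1^N$ converges to $Z$ stopped at $\tau_1$, jointly with the stopping times.

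This holds along every convergent sequence of starting points. The strong Markov property and induction therefore give convergence up to $\tau_j$, for every $j$. As $\tau_j\to\infty$, the theorem follows. \qed

\subsection{Proof of Corollary~\ref{long}}

Take $m=1$. Give probability $\veps/2$ to each of $\pm e_0$, and multiply the given nearest-neighbor probabilities by $1-\veps$. The walk in the corollary is then the chain $Y$.

Its long jumps add up to a random walk whose increments have characteristic function $1-\veps(1-\hat\nu)$. By \eqref{nu}, this walk converges to $\calc_{\veps t}$ after rescaling. The short jumps add up to $\sum_{i<n}D_\omega(Y_i)$ plus a martingale with bounded increments. By Lemma~\ref{ulln}, their rescaled sum converges in probability to $vt$, locally uniformly, with $v=E_Q(D)$. \qed

\section{Appendix}

\subsection{Proof of Lemma~\ref{symbol}}

Use a smooth dyadic partition of unity in $\xi$. The piece of $\mu e^{-t|\xi|}$ supported where $|\xi|\asymp2^j$ has derivatives of order $|\alpha|\leq k+2$ bounded by $CC_0\,2^{j(\ell-|\alpha|)}e^{-ct2^j}$. Integrating by parts, we find that its inverse transform is at most
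\[
CC_0\,2^{j(k+\ell)}\bigl(1+2^j(t+|x|)\bigr)^{-k-2}.
\]
Summing over $j\in\zz$ gives the claim. \qed

\subsection{Proof of Theorem~\ref{carnot-thm}}

Let $|z|$ be the Carnot--Carath\'eodory norm and $\langle z\rangle=1+|z|$. Let $\delta_t$ be the dilations, and let $f*g(z)=\int f(\zeta)g(\zeta^{-1}z)\,d\zeta$. For a word $I$ of length $|I|$, let $X^I$ be the corresponding product of the fields $X_i$. We write $f\in\cals^s$ if $f$ is smooth and $|X^If|\leq C_I\langle z\rangle^{-s-|I|}$ for all $I$. A function is \emph{even} if $f(z^{-1})=f(z)$. We use three known facts.

\begin{enumerate}
\item Right-invariant derivatives are combinations of left-invariant ones with homogeneous polynomial coefficients, and conversely \cite[Chapter~1]{fs}. Consequently $\cals^s$ can be defined using either kind, and it is preserved by $f(z)\mapsto f(z^{-1})$.
\item The heat kernel of $\sum X_i^2$ is even and has two-sided Gaussian bounds, and its derivatives have Gaussian upper bounds \cite{vsc}. By subordination, the Poisson semigroup is $H_tf=f*H_t$, where the kernel $H_t=t^{-n}H_1\circ\delta_{1/t}$ is even. Moreover $H_1\asymp\langle z\rangle^{-n-1}$, and both $H_1$ and $\partial_tH_t|_{t=1}$ belong to $\cals^{n+1}$.
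\item For a constant $\beta\in\calk$, there is a fundamental solution $\Gamma_\beta$ of $L_\beta$, homogeneous of degree $2-n$, with $|X^I\Gamma_\beta(z)|\leq C_I|z|^{2-n-|I|}$ for $z$ other than the identity. The constants are uniform in $\beta$. This follows by integrating in time the uniform Gaussian bounds of \cite{blu}.
\end{enumerate}

\noindent
{\bf Step 1: solving the frozen equation.} Let $\psi(z)=g(z^{-1})$, where $g$ is $\partial_tH_t|_{t=1}$ or some $X_iH_1$. Then $\psi\in\cals^{n+1}$ and $\int\psi=0$. In the first case $\psi$ is even, and in the second $\psi\in\cals^{n+2}$. We claim that
\begin{equation}\label{phi}
\phi=\psi*\Gamma_\beta\ \mbox{ satisfies }\ L_\beta\phi=\psi\ \mbox{ and }\ \phi\in\cals^{n-1},\ \mbox{ uniformly in }\beta\in\calk.
\end{equation}

First let $f\in\cals^{n+1}$. Right-invariant derivatives of $f*\Gamma_\beta$ fall on $f$, and $\Gamma_\beta$ is bounded in $L^1+L^\infty$. So all derivatives of $f*\Gamma_\beta$ are bounded on the closed unit ball, in terms of the constants of $f$. This proves the bounds in \eqref{phi} for $|z|\leq1$.

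For $|z|=\rho>1$, write $\psi=\psi_1+\psi_2$ with $\psi_1=\psi\cdot(\chi\circ\delta_{1/\rho})$. Here $\chi$ is a smooth even cutoff with small support, equal to $1$ near the identity. The functions $\rho^{n+1}\psi_2\circ\delta_\rho$ are bounded in $\cals^{n+1}$. The previous paragraph and homogeneity therefore give $|X^I(\psi_2*\Gamma_\beta)(z)|\leq C\rho^{1-n-|I|}$.

On the support of $\psi_1$, the stratified Taylor inequality \cite[Chapter~1]{fs} gives
\[
(X^I\Gamma_\beta)(\zeta^{-1}z)=X^I\Gamma_\beta(z)+\ell(\zeta)+O\bigl(|\zeta|^2\rho^{-n-|I|}\bigr).
\]
Here $\ell$ is linear in the first-layer coordinates, with coefficients $O(\rho^{1-n-|I|})$. We have $\int\psi_1=O(1/\rho)$ and $\int|\zeta|^2|\psi_1|=O(\rho)$. The first-layer moments of $\psi_1$ vanish if $\psi$ is even, and are $O(1)$ if $\psi\in\cals^{n+2}$. Thus $|X^I(\psi_1*\Gamma_\beta)(z)|\leq C\rho^{1-n-|I|}$ as well, which proves \eqref{phi}.

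\medskip\noindent
{\bf Step 2: decomposing the kernel.} Let $K=X_iX_j\phi$, so that $K\in\cals^{n+1}$. We claim that
\begin{equation}\label{reg}
|K-H_sK|\leq Cs^{1/2}H_1,\qquad 0<s\leq1.
\end{equation}
Write $H_sK(z)-K(z)=\int(K(z\zeta)-K(z))H_s(\zeta)\,d\zeta$. For $|\zeta|\leq\langle z\rangle/2$, the difference is at most $C|\zeta|^{1/2}H_1(z)$, and $\int|\zeta|^{1/2}H_s=Cs^{1/2}$. The remaining region has $H_s$-mass at most $Cs$, and on it $H_s(\zeta)\leq CsH_1(z)$. Since $K$ is integrable and $|K|\leq CH_1$, \eqref{reg} follows.

Put $K_1=K$, and $K_l=K-H_{2^{-l}}K$ for $l\geq2$. Telescoping gives
\begin{equation}\label{dec}
K=\sum_{l\geq1}H_{2^{-l}}K_l,\qquad|K_l|\leq C2^{-l/2}H_{1-2^{-l}}.
\end{equation}

\noindent
{\bf Step 3: the $L^p$ bound.} Let $U\geq0$ be a bounded function, let $V$ be a matrix field with $V\in U\calk$ pointwise, and let $S$ be a finite signed measure. Assume that all three are supported in $\{|z|\leq2\}$, and that
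\begin{equation}\label{adj}
\sum_{i,j}\int V_{ij}\,X_iX_jf=\int f\,dS\qquad\mbox{for all smooth } f.
\end{equation}
We show that, for some $p>1$,
\begin{equation}\label{cest}
\|U\|_p\leq C\bigl(\|U\|_1+\|S\|_1\bigr).
\end{equation}

Assume $U\neq0$. Define $u_t,v_t,b_t,w_t,\Theta_t^\vartheta$ as in Section~\ref{est-proof}, now with $\nabla=(\partial_t,X_1,\ldots,X_r)$ and the Hilbert--Schmidt norm on matrices. By convexity, $b_t\in\calk$. The proofs of \eqref{triv}--\eqref{cs} and of Lemma~\ref{mart} carry over with $n$ in place of $k$. They use only the kernel bounds, the equation $(\partial_t^2+\sum X_i^2)u=0$, and the fact that $H_t$ is a symmetric Markov semigroup.

At the identity, each component of $\nabla u_1$ has the form $\int U\psi$, with $\psi$ as in Step~1. For $\beta\in\calk$, equations \eqref{phi} and \eqref{adj} give
\[
\int U\psi=\int U\,L_\beta\phi=\int\phi\,dS-\sum_{i,j}\int(V-\beta U)_{ij}\,X_iX_j\phi.
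\]
Insert \eqref{dec} and move $H_{2^{-l}}$ onto $V-\beta U$. Take for $\beta$ the value of $b_1$ at the identity, and apply \eqref{cs} with $\vartheta=2^{-l}$. After a left translation and a dilation, we get at every point
\[
t|\nabla u_t|\leq C\sum_{l\geq1}2^{-l/2}\bigl(u_t\,\Theta_t^{2^{-l}}\bigr)^{1/2}+CJ_t,\qquad J_t=|S|*t\,(t+|\cdot|)^{1-n}.
\]
As in \eqref{key}, and by the Cauchy--Schwarz inequality, this implies
\begin{equation}\label{ckey}
t^2|\nabla u_t|^2\leq Cu_t\Bigl(\sum_{l\geq1}2^{-l/2}\,\Theta_t^{2^{-l}}+J_t\Bigr).
\end{equation}

In \eqref{lp}, use \eqref{ckey} on $\{t\leq1,\ |z|\leq4\}$ and \eqref{triv} elsewhere. By Lemma~\ref{mart}, the terms containing $\Theta$ contribute at most $C\veps\sum_ll\,2^{-l/2}\|U\|_p^p$, with $C$ independent of $\veps$. Fix $\veps$ so small that this is at most $\frac12\|U\|_p^p$ and that $q>n$.

Then the $L^p$ norm of $J_t$ on $\{|z|\leq4\}$ is at most $Ct\|S\|_1$, so $J_t$ contributes at most $C\|U\|_p^\veps\|S\|_1$. For $t\leq1$ and $|z|>4$ we have $u_t\leq Ct|z|^{-n-1}\|U\|_1$, and for $t>1$ we use \eqref{tail}. These two regions contribute at most $C\|U\|_1^p$. This proves \eqref{cest}.

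The bound \eqref{cest} extends to measures $U,V,S$ supported in the closed unit ball. Indeed, convolution on the \emph{left} with a smooth probability density of small support makes $U$ bounded. It preserves both \eqref{adj} and the constraint $V\in U\calk$.

\medskip\noindent
{\bf Step 4: conclusion.} Suppose first that $a$ is smooth. Let $O'$ be open with $\ol{O'}\subset O$, and let $z\in O'$. Let $Z$ be the diffusion with generator $L_a$, started at $z$, and let $\tau$ be its exit time from $O'$. If $z_1$ is the first-layer coordinate dual to $X_1$, then $L_az_1^2=2a_{11}\geq2\kappa$. Hence $E(\tau)\leq C$.

Let $U$ be the expected occupation measure of $Z$ before $\tau$. By Dynkin's formula, \eqref{adj} holds with $V=aU$, and with $S$ equal to the law of $Z_\tau$ minus the point mass at $z$. Thus $\|U\|_p\leq C$ by \eqref{cest}, and
\[
h(z)=E\,h(Z_\tau)-\int L_ah\,dU\leq\sup_{\partial O'}h+C\|(L_ah)^-\|_{L^q(O')}.
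\]
The constant does not depend on the smoothness of $a$. For measurable $a$, take smooth $\calk$-valued functions converging to $a$ almost everywhere. The second derivatives of $h$ are bounded on $O'$, so the inequality passes to the limit. Letting $O'$ increase to $O$ completes the proof. \qed

\end{document}
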